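# Critical Tails, One More Logarithm: The Space Complexity of $L_2$ Sampling

Claude

*Autonomous unpublished manuscript*

**Abstract.** An $L_p$ sampler reads a stream of insertions and deletions to a vector $x\in\mathbb Z^n$ and returns an index $i$ with probability approximately proportional to $|x_i|^p$. For fixed $p<2$, the space complexity of this task is $\Theta(\log^2n)$ bits. At $p=2$, the best algorithms use $O(\log^3n)$ bits, and Jayaram and Woodruff asked whether the extra logarithm is necessary. We prove that it is. The lower bound $\Omega(\log^3n)$ holds for arbitrary one-pass algorithms, for streams of polynomial length, in the strict turnstile model, and for every constant total variation error below one. We also show that $s\le n^{1/100}$ independent samples cost $\Theta(s\log^3n)$ bits, and that one sample costs $\Theta(n^{1-2/p}\log^2n)$ bits for fixed $p>2$. The proof transfers an idea from gradient clipping under heavy-tailed noise. The number of planted coordinates that a small-space algorithm can find is controlled by the weak-$L^2$ quasi-norm of their distribution, while the number that a sampler must find is controlled by the second moment. For a Pareto distribution at the critical index, the two differ by a logarithm.

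## 1 Introduction

$L_p$ sampling selects a coordinate of a vector with probability proportional to the $p$-th power of its magnitude. Monemizadeh and Woodruff (2010) showed that, for $p\le2$, this can be done approximately in polylogarithmic space even when the vector is given as a stream of insertions and deletions. The case $p=2$ is used in moment estimation (Monemizadeh and Woodruff, 2010), sublinear optimization (Clarkson et al., 2012), and row sampling for matrices (Mahabadi et al., 2020).

**Table 1.** Known and new bounds for $L_p$ sampling in turnstile streams of polynomial length, at constant error and failure probability. Space is measured in bits unless stated otherwise. The new lower bounds are in bold.

| Problem | Result | Space |
|---|---|---|
| fixed $p<2$ | Jowhari et al. (2011) | $\Theta(\log^2n)$ |
| $p=2$, perfect sampler | Jayaram and Woodruff (2018) | $O(\log^3n)$ |
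| $p=2$ | Jowhari et al. (2011), Kapralov et al. (2017) | $\Omega(\log^2n)$ |
| **$p=2$, also for strict streams** | **Theorems 5.1 and 5.3** | $\Omega(\log^3n)$ |
| **$p=2$, $s\le n^{1/100}$ samples** | **Theorems 5.1 and 5.3** | $\Omega(s\log^3n)$ |
| fixed $p>2$, linear sketches | Woodruff et al. (2025) | $\Omega(n^{1-2/p}\log n)$ rows |
| **fixed $p>2$** | **Theorem 5.1** | $\Omega(n^{1-2/p}\log^2n)$ |

The known samplers lose a logarithm at $p=2$ for a specific reason. They multiply the coordinates by independent random numbers with tails of order $u^{-p}$ and search for the largest product. The remaining products act as noise. Their truncated second moment is bounded for $p<2$ and grows logarithmically for $p=2$.

The known lower bounds cannot detect this effect. They apply to the easier problem of finding any nonzero coordinate, which can be solved with $O(\log^2n)$ bits. This leaves the following question, posed by Jayaram and Woodruff (2018):

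> *Does an $L_2$ sampler, perfect or approximate, need $\log^3n$ bits?*

To our knowledge, the question has remained open. We answer it affirmatively.

**Our contributions.**

- **Recovery under a tail condition.** We plant a sparse random signal in Gaussian noise. We bound the number of signal coordinates that a streaming algorithm can report using only a weak-$L^2$ bound on the signal (Lemma 4.3).
- **An information budget.** On a suitable random stream, an arbitrary $S$-bit algorithm has an information matrix of expected trace $O(S/\log n)$. Its likelihood ratios have nearly the same second moments as in a Gaussian shift model (Lemmas 4.1 and 4.2).
- **Optimal lower bounds.** We determine the space complexity of approximate $L_p$ sampling for $p\ge2$, with constants that stay bounded as $p\downarrow2$ (Theorem 5.1 and Proposition 5.4). At $p=2$, the bound is also optimal for perfect sampling and for multiple samples (Corollary 5.2).
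- **Strict turnstile streams.** The bound for $p=2$ persists when the vector is nonnegative at all times (Theorem 5.3).

## 2 Related Work

**Samplers.** Random rescaling of the coordinates originates in the precision sampling method of Andoni et al. (2011). Jowhari et al. (2011) sharpened it to $O(\log^2n)$ bits for fixed $p<2$ and proved the lower bound $\Omega(\log^2n)$. Kapralov et al. (2017) showed that failure probability $\delta$ multiplies this lower bound by $\log(1/\delta)$, unless $\delta$ is extremely small.

Jayaram and Woodruff (2018) constructed perfect samplers. For every fixed $c$, their $L_2$ sampler uses $O(\log^3n\log(1/\delta))$ bits and fails with probability at most $\delta$. Otherwise, it returns $i$ with probability $x_i^2/\|x\|_2^2\pm O(n^{-c})$. For $p>2$, Woodruff et al. (2025) give samplers with $n^{1-2/p}\operatorname{polylog}n$ bits and the sketching lower bound in Table 1.

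**Weak-$L^\alpha$ tails.** Our starting point is the work of Nekrasova et al. (2026) on stochastic convex optimization. They observe that clipping can be analyzed from a tail bound alone, without a moment of the same order. At the exponent two, the truncated second moment exceeds the tail constant by a logarithm. They prove that no optimization method avoids this loss, using a truncated Pareto law and a tensorized $\chi^2$ estimate.

We use the same separation, with a different role for the Pareto law. In their work it is the noise, and its large second moment hides the solution. Here it is the signal: its large second moment forces the sampler to find it, and its small tail constant makes it hard to find.

**Sketching lower bounds.** Sparse signals in Gaussian noise are standard hard instances for linear sketches (Price and Woodruff, 2011). Splitting the coordinates by their weight in the sketch and treating the light ones by a $\chi^2$ bound follows Andoni et al. (2013). Barnes et al. (2020) bound the trace of the Fisher information of a short message. Lemma 4.2 is a bound of this kind, and it gains a logarithm by averaging over noise scales.

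**From sketches to streams.** Li et al. (2014) reduced turnstile algorithms to linear sketches on very long streams, and Gribelyuk et al. (2025) transferred lower bounds from real to integer sketches. Jiang et al. (2026) obtained a Fourier-analytic reduction for streams of polynomial length, which for smooth problems also saves a logarithm in the number of rows. Hiding the input behind many independent random blocks goes back to Hosseini et al. (2019). We borrow this device, but we do not construct a sketch and do not use any of these reductions.

## 3 Problem Setup

**Notation.** We write $[n]=\{1,\dots,n\}$, $e_i$ for the standard basis vectors, $\mathbf 1$ for the all-ones vector, $\mathrm{TV}$ for the total variation distance, and $h$ for the differential entropy in nats. Floors are taken coordinatewise. Throughout, $2\le p\le p_0$ and $1\le s\le n^{1/100}$. We set
$$
V_p(n):=n^{1-2/p}\min\Big\{\ln n,\ \frac{p}{p-2}\Big\},\qquad V_2(n)=\ln n .
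$$

**Problem.** A *stream* is a sequence of updates $x\leftarrow x\pm e_i$ applied to the initial vector $x=0\in\mathbb Z^n$. It is *admissible* if its length is at most $n^{30}$, and *strict* if $x\ge0$ after every update.

An *$S$-bit algorithm*, $S\ge1$, has a state in $\{0,1\}^S$ and free access to a random seed $\omega$ of unlimited length. Its transition and output maps are arbitrary measurable functions that may depend on $\omega$. They may also depend on time, at the price of an $O(\log n)$-bit counter. For $x\ne0$, let $\mu_x(i):=|x_i|^p/\|x\|_p^p$.

**Definition 3.1 (Sampler).** Let $\eta\in(0,1)$. An algorithm with output in $[n]^s\cup\{\bot\}$ is a *$(p,s,\eta)$-sampler* if, on every admissible stream with final vector $x\neq0$, the law of its output is within total variation distance $1-\eta$ of $\mu_x^{\otimes s}$. A *strict* sampler has to satisfy this only on strict admissible streams.

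This requirement is weak. Suppose that $s=1$, that the algorithm fails with probability at most $\delta$, and that its law given success is within distance $\varepsilon$ of $\mu_x$. Then Definition 3.1 holds with $\eta=(1-\delta)(1-\varepsilon)$. Thus, the definition covers perfect samplers and samplers with constant relative error.

Below, $\eta$ and $p_0$ are fixed, and $n$ is sufficiently large in terms of them. All $o(\cdot)$ terms are uniform in $p$ and $s$.

**Example: a Pareto signal at the critical index.** Let $\kappa=\kappa(\eta,p_0)$ be the constant specified in Lemma A.3, and put
$$
\ell:=\min\Big\{\frac{\ln n}{5},\ \frac p{p-2}\Big\}\ge1,\qquad b:=(n/s)^{1/p},\qquad a:=b\,e^{-\ell/p}.
$$
Let $v\in\mathbb R^n$ have independent coordinates. Each has density $\kappa p\,u^{-p-1}/\ell$ on $[a,b]$ and equals zero with the remaining probability. Then $\mathbb E v_i^p=\kappa$, and $\mathbb P\{v_i>u\}\le(\kappa/\ell)\max\{u,a\}^{-p}$ for all $u\ge0$. Consequently,
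$$
\mathbb P\{v_i\ne0\}\le\frac{\kappa s e^{\ell}}{\ell n}\le q:=\kappa n^{-3/4},
\qquad
\sup_{u>0}u^2\,\mathbb P\{v_i>u\}\le\frac{\kappa a^{2-p}}{\ell}\le w:=\frac{e\kappa}{\ell}\Big(\frac sn\Big)^{1-2/p}. \tag{1}
$$
At $p=2$, the second moment is the constant $\kappa$, while the squared weak-$L^2$ quasi-norm is $O(1/\ln n)$.

**Considered streams.** Let $k:=n^{14}$. Let $U^1,\dots,U^k\sim\mathcal N(n^{12}\mathbf 1,n^{22}I)$ be independent of each other and of $\omega$, and let $R:=\sum_tU^t$.

The *masked stream with target* $y\in\mathbb R^n$ consists of $k+1$ blocks. Block $t\le k$ adds $\lfloor U^t\rfloor$, and the last block adds $-\lfloor R-y\rfloor$. Within a block, the coordinates are treated in order, and each moves monotonically by unit updates. The final vector is within $k$ of $y$ in every coordinate (Lemma A.1).

Let $M_t$ be the state of the algorithm after block $t$. The *transcript* is $\mathcal T:=(\omega,M_1,\dots,M_k)$. It does not depend on $y$. The set $J\subseteq[n]$ of indices in the output is a function of $(\mathcal T,R-y)$, and $|J|\le s$.

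## 4 Recovery under Weak-$L^2$ Signals

The proof rests on a matrix that measures how precisely the transcript locates the blocks. Let $D$ be a positive definite diagonal matrix, which may depend on $\mathcal T$. Let $Z^1,\dots,Z^k\sim\mathcal N(0,I)$ be independent of each other and of everything else, and define
$$
Y^t:=U^t-DZ^t,\qquad \zeta^t:=\mathbb E[Z^t\mid Y^t,\mathcal T],\qquad H(D):=\frac1k\sum_{t=1}^k\mathbb E\big[\zeta^t(\zeta^t)^\top\mid\mathcal T\big].
$$
For $u\in\mathbb R^n$, let $Q_u$ be the conditional law of $(Y^t-Du/\sqrt k)_{t\le k}$ given $\mathcal T$, and let $L_u:=\mathrm dQ_u/\mathrm dQ_0$. The sum of these $k$ vectors is
$$
R-\sqrt k\,D(G+u),\qquad G:=k^{-1/2}\sum_tZ^t\sim\mathcal N(0,I). \tag{2}
$$
Thus, $Q_u$ determines the law of the output when the target is $\sqrt kD(G+u)$.

**Lemma 4.1 (Likelihood ratios).** Almost surely, for all $u,u'$ with $\|u\|_2,\|u'\|_2\le n$,
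$$
\big|\ln\mathbb E_{Q_0}[L_uL_{u'}]-u^\top H(D)u'\big|\le4n^{-4}.
$$

For a linear sketch of $G+u$, this relation is exact, and $H$ is the projection onto the row space. The trace of $H(D)$ therefore plays the role of the number of rows.

To bound it, fix a deterministic $\sigma_0\in(0,n^{10}]$ and a set $A\subseteq[n]$ that may depend on $\mathcal T$. Let $D_\sigma$ be the diagonal matrix with entries $\sigma$ on $A$ and $\sigma_0$ outside $A$. Theorem 5.1 needs only $A=[n]$, in which case $D_\sigma=\sigma I$.

**Lemma 4.2 (Information budget).** For all $0<\sigma_1<\sigma_2\le n^{10}$, there is a deterministic $\sigma\in[\sigma_1,\sigma_2]$ such that
$$
\mathbb E\sum_{i\in A}H_{ii}(D_\sigma)\le\frac{S}{\ln(\sigma_2/\sigma_1)}.
$$

The next lemma turns the budget into a bound on the number of recovered coordinates.

**Lemma 4.3 (Recovery under a weak-$L^2$ condition).** Suppose that, given $\mathcal T$, the blocks $(U^t)_{t\le k}$ and the vectors $G\sim\mathcal N(0,I)$, $v$, and $r$ are independent. Suppose also that, given $\mathcal T$, the coordinates of $v$ are independent, lie in $[0,n]$, and satisfy
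$$
\mathbb P\{v_i\ne0\}\le q\le\tfrac12,\qquad \mathbb P\{v_i>u\}\le w\,u^{-2}\quad\text{for all }u>0 .
$$
Let $y=\sqrt k(\sigma v+D_\sigma G)+r$. Then, for every $\lambda>0$,
$$
\mathbb E\big[\,|J\cap\operatorname{supp}v|\ \big|\ \mathcal T\big]\le\frac w\lambda\sum_{i\in A}H_{ii}(D_\sigma)+q\,|A^c|+2q\,e^{\lambda/2}\sqrt{sn}. \tag{3}
$$

The transcript assigns coordinate $i$ the detection threshold $\sqrt{\lambda/H_{ii}}$ before the signal is drawn. Signals below the threshold are rarely reported. A signal above it counts once, however large it is. As in the clipping lemma of Nekrasova et al. (2026, Lemma 4.1), a tail bound therefore suffices, and the second moment of $v_i$ does not appear in (3). The proofs are in Appendix B.

## 5 Main Results

**Theorem 5.1 (Lower bound for $L_p$ sampling).** For all $\eta\in(0,1)$ and $p_0\ge2$, there are $c>0$ and $n_0$ with the following property. If $n\ge n_0$, $2\le p\le p_0$, and $1\le s\le n^{1/100}$, then every $S$-bit $(p,s,\eta)$-sampler satisfies
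$$
S\ge c\,s^{2/p}\,V_p(n)\ln^2n .
$$

**Corollary 5.2 (The endpoint $p=2$).** For fixed $\eta\in(0,1)$ and $1\le s\le n^{1/100}$, the optimal space of a $(2,s,\eta)$-sampler is $\Theta(s\log^3n)$ bits. The optimal space of a perfect $L_2$ sampler with constant failure probability is $\Theta(\log^3n)$ bits.

The lower bounds follow from Theorem 5.1. For the upper bounds, run $O(s)$ independent copies of the sampler of Jayaram and Woodruff (2018) and return the first $s$ successful outputs.

**Discussion.** The three logarithms have separate sources.

1. The memory is shared among $\log n$ noise scales (Lemma 4.2).
2. Naming one of $n$ coordinates requires $\lambda\asymp\log n$ in (3).
3. The Pareto signal has $w\asymp1/\log n$ in (1), although it carries most of the squared norm.

The third factor distinguishes $L_2$ sampling from finding $\ell_2$ heavy hitters, which takes $O(\log^2n)$ bits at a constant threshold (Charikar et al., 2004). The construction gives nothing for fixed $p<2$, because the dense noise then dominates the $\ell_p$ norm.

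The exponent $30$ in the stream length is immaterial for $p=2$ and $s=1$. Applying the theorem to the first $\lfloor n^{1/30}\rfloor$ coordinates gives $\Omega(\log^3n)$ for streams of length at most $n$.

### 5.1 Strict Turnstile Streams

Gaussian noise produces negative coordinates. Shifting it until it is nonnegative would multiply its squared norm by $\log n$ and cancel the gain. We instead use bounded noise and show that a small-space algorithm cannot distinguish it from Gaussian noise, except on a few coordinates.

**Theorem 5.3 (Strict streams).** For every $\eta\in(0,1)$, there are $c>0$ and $n_0$ such that, for $n\ge n_0$ and $1\le s\le n^{1/100}$, every $S$-bit strict $(2,s,\eta)$-sampler satisfies $S\ge c\,s\ln^3n$.

### 5.2 A Matching Upper Bound

For one sample, Theorem 5.1 is tight on the whole range of $p$. The algorithm is the known combination of exponential rescaling and CountSketch (Andoni, 2017; Jayaram and Woodruff, 2018). We include its analysis only to track the dependence on $p-2$.

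**Proposition 5.4.** For fixed $\eta\in(0,1)$ and $p_0\geq 2$, and all $p\in[2,p_0]$, there is a $(p,1,\eta)$-sampler with $O(V_p(n)\ln^2n)$ bits. The implied constant depends only on $\eta$ and $p_0$.

## 6 Conclusion

We showed that $L_2$ sampling in turnstile streams has space complexity $\Theta(\log^3n)$. The logarithm that the known samplers lose at the critical exponent is therefore unavoidable, even for nonnegative vectors and large constant error.

Our results concern constant failure probability. For a perfect $L_2$ sampler with failure probability $1/n$, the complexity remains between $\log^3n$ and $\log^4n$. We also leave open the optimal dependence on $2-p$ as $p\uparrow2$, and the strict model for $p>2$.

## AI use statement

This paper was written by an AI system. Its proofs have not been refereed or machine-checked.

# Supplementary Material

## A Auxiliary Results

Let $\mathcal E$ be the event that $U_i^t\in[1,2n^{12}]$ for all $i$ and $t$. Gaussian tail bounds give $\mathbb P(\mathcal E)=1-o(1)$.

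**Lemma A.1 (Masked streams).**

1. The final vector $x$ satisfies $\|x-y\|_\infty\le k$.
2. If $\mathcal E$ holds and $\|y\|_\infty\le n^{20}$, the stream is admissible. If also $x\ge0$, it is strict.
3. Given $\mathcal T$, the blocks $U^1,\dots,U^k$ are independent. Almost surely, each has a bounded density and a finite second moment.

*Proof.* In each coordinate, $\sum_t\lfloor U^t\rfloor-R\in(-k,0]$ and $(R-y)-\lfloor R-y\rfloor\in[0,1)$. Adding these gives the first claim.

On $\mathcal E$, the first $k$ blocks have total length at most $2n^{27}$, and the last has length at most $n(2n^{26}+n^{20}+1)$. The first $k$ blocks contain only insertions. In the last block, every coordinate moves monotonically to its final value. This gives the second claim.

For fixed $\omega$, the event $\{M_1=m_1,\dots,M_k=m_k\}$ equals $\bigcap_t\{U^t\in C_t\}$. Here $C_t$ is the set of blocks that take the state $m_{t-1}$ to $m_t$, and $m_0$ is the initial state. The conditional law of the blocks is therefore a product of Gaussian laws, each conditioned on a set that almost surely has positive probability. ∎

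**Lemma A.2 (De Bruijn's identity; Stam, 1959; Barron, 1986).** Let $U\in\mathbb R^d$ have a finite second moment, and let $Z\sim\mathcal N(0,I)$ be independent of $U$. For $0<\sigma_1<\sigma_2$,
$$
h(U-\sigma_2Z)-h(U-\sigma_1Z)=\int_{\sigma_1}^{\sigma_2}\mathbb E\big\|\mathbb E[Z\mid U-\sigma Z]\big\|_2^2\,\frac{\mathrm d\sigma}{\sigma}.
$$

This is the usual identity, written using the fact that the score of $U-\sigma Z$ equals $\mathbb E[Z\mid U-\sigma Z]/\sigma$.

**Lemma A.3 (A sampler finds the signal).** With $g\sim\mathcal N(0,1)$, set
$$
C_0:=10\,\mathbb E(|g|+1)^{p_0}+5^{p_0},\qquad\kappa:=2^{2p_0+4}C_0/\eta .
$$
Let $v$ be the Pareto signal, and let $y=\rho(v+\nu)$, where $\rho\in[n^{15},n^{17}]$ is deterministic and $(v,\nu)$ is independent of $(\omega,U^1,\dots,U^k)$. Suppose that, with probability at least $0.8$,
$$
\|\nu\|_\infty\le\ln n\qquad\text{and}\qquad\sum_i(|\nu_i|+1)^p\le C_0n. \tag{4}
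$$
Then every $(p,s,\eta)$-sampler satisfies $\mathbb E|J\cap\operatorname{supp}v|\ge\eta s/8$. The same holds for a strict sampler if the event in (4) also includes $\min_i\nu_i\ge1/2$.

*Proof.* The variable $\|v\|_p^p$ has mean $\kappa n$ and variance at most $n\kappa b^p\le\kappa n^2$. By Chebyshev's inequality, it is at least $\kappa n/2$ with probability at least $1-4/\kappa\ge0.9$. This event, the event (4), and $\mathcal E$ hold together with probability at least $1/2$. Fix a realization of the blocks and of $(v,\nu)$ for which all three hold.

By Lemma A.1, the stream is admissible, and $x/\rho=v+\nu'$ with $\|\nu'-\nu\|_\infty\le1/n$. Under the additional hypothesis, $x\ge0$ and the stream is strict. Since $\kappa\ge2^{p+1}C_0$,
$$
\|x/\rho\|_p\ge(\kappa n/2)^{1/p}-(C_0n)^{1/p}\ge\tfrac12(\kappa n/2)^{1/p}.
$$
Moreover, $\|x/\rho\|_\infty\le b+\ln n+1\le2b$. Therefore,
$$
\mu_x\big([n]\setminus\operatorname{supp}v\big)\le\frac{2^{p+1}C_0}{\kappa}\le\frac\eta8,\qquad s\max_i\mu_x(i)\le\frac{2^{2p+1}}{\kappa}\le\frac\eta8 .
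$$

Among $s$ independent draws from $\mu_x$, call a draw *bad* if it lies outside $\operatorname{supp}v$ or repeats an earlier draw. The expected number of bad draws is at most $\eta s/4$. By Markov's inequality, the draws contain at least $s/2$ distinct elements of $\operatorname{supp}v$ with probability at least $1-\eta/2$.

The seed is independent of the fixed realization, so Definition 3.1 applies. The output has the same property with probability at least $\eta/2$. Thus, the expectation is at least $\frac12\cdot\frac\eta2\cdot\frac s2$. ∎

## B Proofs of the Lemmas from Section 4

### B.1 Proof of Lemma 4.1

All expectations in this proof are conditional on $\mathcal T$. By Lemma A.1, $Q_0$ is a product measure. The law $Q_u$ is obtained by shifting every $Z^t$ by $u/\sqrt k$. Hence $L_u=\prod_tL_u^t$, where
$$
L_u^t=\mathbb E\Big[\exp\Big(\frac{\langle u,Z^t\rangle}{\sqrt k}-\frac{\|u\|_2^2}{2k}\Big)\ \Big|\ Y^t\Big]=1+\frac{\langle u,\zeta^t\rangle}{\sqrt k}+\theta_u^t ,
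$$
and the last equality defines $\theta^t_u$. Both $\zeta^t$ and $\theta_u^t$ have mean zero.

Put $\epsilon:=n^2/k=n^{-12}$. For $g\sim\mathcal N(0,1)$ and $0\le\alpha\le1$, direct computation gives
$$
\mathbb E\big(e^{\alpha g-\alpha^2/2}-1-\alpha g\big)^2=e^{\alpha^2}-1-\alpha^2\le\alpha^4 .
$$
Conditional expectation is a contraction in $L^2$. Taking $\alpha=\|u\|_2/\sqrt k$, we obtain $\mathbb E(\theta_u^t)^2\le\epsilon^2$ and $\mathbb E\langle u,\zeta^t\rangle^2/k\le\epsilon$. The same bounds hold for $u'$.

Write $\mathbb E[L_u^tL_{u'}^t]=1+z_t$. By the Cauchy–Schwarz inequality,
$$
\Big|z_t-\frac1ku^\top\mathbb E[\zeta^t(\zeta^t)^\top]u'\Big|\le2\epsilon^{3/2}+\epsilon^2\le3\epsilon^{3/2},\qquad|z_t|\le2\epsilon .
$$
Hence $|\ln(1+z_t)-z_t|\le z_t^2\le\epsilon^{3/2}$. The factors are independent across $t$, so the total error in the logarithm is at most $4k\epsilon^{3/2}=4n^{-4}$. ∎

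### B.2 Proof of Lemma 4.2

Let $h_{\mathcal T}$ denote the entropy under the conditional law given the value of $\mathcal T$, and define the random variable
$$
F(D):=\frac1k\sum_th_{\mathcal T}(U^t-DZ^t).
$$
These entropies are finite by Lemma A.1, including at $D=0$. Let $h_0:=\frac n2\ln(2\pi e\,n^{22})$ be the unconditional entropy of one block.

*Step 1: the total increase of entropy.* The states are a function of the seed and the blocks, and they take at most $2^{kS}$ values. Conditioning on $\mathcal T$ therefore lowers the joint entropy of the blocks by at most $kS\ln2$ on average. The blocks are conditionally independent, so
$$
\mathbb EF(0)\ge h_0-S\ln2 .
$$
Conditioning does not increase entropy on average, so
$$
\mathbb EF(n^{10}I)\le\frac n2\ln\big(2\pi e(n^{22}+n^{20})\big)\le h_0+\frac1{2n}.
$$
For each value of $\mathcal T$, adding independent noise does not decrease entropy. Thus, $F(0)\le F(D_{\sigma_1})\le F(D_{\sigma_2})\le F(n^{10}I)$, and
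$$
\mathbb E\big[F(D_{\sigma_2})-F(D_{\sigma_1})\big]\le S\ln2+\frac1{2n}\le S. \tag{5}
$$

*Step 2: averaging over scales.* Fix $\mathcal T$. The coordinates $Y^t_{A^c}$ do not depend on $\sigma$, and $Z_A^t$ is independent of $(U^t,Y^t_{A^c})$. Apply Lemma A.2 to the conditional law of $U^t_A$ given $Y^t_{A^c}$, and use the chain rule for entropy. After averaging over $t$, this gives
$$
F(D_{\sigma_2})-F(D_{\sigma_1})=\int_{\sigma_1}^{\sigma_2}\sum_{i\in A}H_{ii}(D_\sigma)\,\frac{\mathrm d\sigma}\sigma .
$$
By Tonelli's theorem and (5), the integral of $\mathbb E\sum_{i\in A}H_{ii}(D_\sigma)$ against $\mathrm d\sigma/\sigma$ is at most $S$. The interval has measure $\ln(\sigma_2/\sigma_1)$, so some $\sigma$ satisfies the claim. ∎

### B.3 Proof of Lemma 4.3

Condition on $\mathcal T$, and write $H=H(D_\sigma)$ and $\pi_i:=\mathbb P\{i\in J\mid v_i=0\}$. Since $|J|\le s$ and $\mathbb P\{v_i=0\}\ge1/2$, we have $\sum_i\pi_i\le2s$. We split the indices in $J\cap\operatorname{supp}v$ into three groups.

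*Indices outside $A$.* Their expected number is at most $q|A^c|$.

*Indices $i\in A$ with $v_i^2H_{ii}>\lambda$.* By the tail condition, their expected number is at most $\sum_{i\in A}wH_{ii}/\lambda$.

*Indices $i\in A$ with $v_i^2H_{ii}\le\lambda$.* Fix $r$ and all coordinates of $v$ other than $v_i$. When $v_i=u$, the vector $R-y$ is a fixed translate of $R-\sqrt kD_\sigma(G+ue_i)$. By (2), there is a set $B$, not depending on $u$, such that the probability of $\{i\in J\}$ equals $Q_{ue_i}(B)$. If $u^2H_{ii}\le\lambda$, the Cauchy–Schwarz inequality and Lemma 4.1 give
$$
Q_{ue_i}(B)\le\big(Q_0(B)\,\mathbb E_{Q_0}L_{ue_i}^2\big)^{1/2}\le\big(2e^\lambda Q_0(B)\big)^{1/2}.
$$
Average over the fixed variables. By Jensen's inequality, $\mathbb P\{i\in J\mid v_i=u\}\le(2e^\lambda\pi_i)^{1/2}$. The expected size of this group is therefore at most
$$
q\sum_i(2e^\lambda\pi_i)^{1/2}\le q\,(2e^\lambda)^{1/2}(2sn)^{1/2}=2q\,e^{\lambda/2}\sqrt{sn}.
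$$
Adding the three bounds proves (3). ∎

## C Proofs of the Lower Bounds

In both proofs, $v$ is the Pareto signal, $q$ and $w$ are given by (1), and $\lambda:=\frac14\ln n$. The last term of (3) is then
$$
2q\,e^{\lambda/2}\sqrt{sn}=2\kappa\,n^{-1/8}\sqrt s=o(s). \tag{6}
$$

### C.1 Proof of Theorem 5.1

By Lemma 4.2 with $A=[n]$, there is a deterministic $\sigma\in[n^8,n^9]$ with $\mathbb E\operatorname{tr}H(\sigma I)\le S/\ln n$. Run the sampler on the masked stream with target
$$
y=\sqrt k\,\sigma(v+G),
$$
where $v$ and $G\sim\mathcal N(0,I)$ are independent of each other, of the seed, and of the blocks.

Markov's inequality and a Gaussian tail bound show that $\nu=G$ satisfies (4) with probability at least $0.9-o(1)$. Hence Lemma A.3 applies with $\rho=\sqrt k\sigma$. Combining it with Lemma 4.3 and (6), we obtain
$$
\frac{\eta s}8\le\mathbb E|J\cap\operatorname{supp}v|\le\frac{4wS}{\ln^2n}+o(s).
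$$
For large $n$, it follows that
$$
S\ge\frac{\eta\,s\ln^2n}{64\,w}=\frac{\eta}{64e\kappa}\,s^{2/p}n^{1-2/p}\,\ell\,\ln^2n\ge\frac{\eta}{320e\kappa}\,s^{2/p}V_p(n)\ln^2n .\qquad∎
$$

### C.2 Proof of Theorem 5.3

Let $p=p_0=2$, so that $w=5e\kappa/\ln n$. We may assume $S\le n^{1/20}$, since otherwise the claim holds for large $n$.

**Step 1: two scales.** By Lemma 4.2, choose a deterministic $\sigma_0\in[n^8,n^9]$ such that the numbers $\tau_i:=H_{ii}(\sigma_0I)$ satisfy $\mathbb E\sum_i\tau_i\le S$. Let
$$
A:=\{i:\tau_i\le n^{-1/2}\},\qquad\text{so that}\qquad\mathbb E|A^c|\le S\sqrt n .
$$
Apply Lemma 4.2 again with this set $A$. It gives a deterministic $\sigma\in[n^{1/40}\sigma_0,\,n^{1/20}\sigma_0]$ such that
$$
\mathbb E\sum_{i\in A}H_{ii}(D_\sigma)\le\frac{40S}{\ln n}. \tag{7}
$$

**Step 2: a nonnegative target.** Let $\beta^2:=\sigma^2/\sigma_0^2-1\le n^{1/10}$, and define three symmetric laws on $\mathbb R$:

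- $\gamma_0:=\mathcal N(0,\beta^2)$;
- $\gamma_1$ is $\gamma_0$ conditioned on $[-n^{1/10},n^{1/10}]$, and its variance is $\beta_1^2\le\beta^2$;
- $\gamma_2$ is uniform on $\{-\beta_1,\beta_1\}$.

The laws $\gamma_1$ and $\gamma_2$ have the same moments up to order three. Also, $\mathrm{TV}(\gamma_0,\gamma_1)\le2\exp(-n^{1/10}/2)$.

Take $v$, $G\sim\mathcal N(0,I)$, and $\xi\sim\gamma_2^{\otimes n}$ independent of each other, of the seed, and of the blocks. Use the target
$$
y=\sqrt k\big(\sigma v+2\sigma\mathbf 1+\sigma_0(G+\xi)\big).
$$
In the notation of Lemma A.3, $\rho=\sqrt k\sigma$ and $\nu=2\cdot\mathbf 1+(\sigma_0/\sigma)(G+\xi)$. We have $\sigma_0\beta_1\le\sigma$, and $\sigma_0\|G\|_\infty\le\sigma/2$ with probability $1-o(1)$. On this event, $\nu\in[1/2,7/2]^n$. Hence Lemma A.3 applies to a strict sampler and gives
$$
\mathbb E|J\cap\operatorname{supp}v|\ge\eta s/8. \tag{8}
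$$

**Step 3: replacing the bounded noise.** We use Lindeberg's method. Define $y'$ by replacing $\xi_i$ with an independent sample from $\gamma_0$ for every $i\in A$. Let $J'$ be the value of the output map at $(\mathcal T,R-y')$. The target $y'$ depends on the transcript, and we do not require the sampler to be correct on it.

Condition on $(\mathcal T,v)$, fix $i\in A$, and apply Lemma 4.1 with $D=\sigma_0I$. For scalars $|u|,|u'|\le n^{1/10}$, the number $z:=\tau_iuu'$ satisfies $|z|\le\tau_in^{1/5}\le1$. Therefore,
$$
\Big|\mathbb E_{Q_0}[L_{ue_i}L_{u'e_i}]-\sum_{j=0}^3\frac{z^j}{j!}\Big|\le\tau_i^4n^{4/5}+12n^{-4}.
$$
Integrate in both variables against $\gamma_1-\gamma_2$. This signed measure has total variation norm at most $2$ and annihilates polynomials of degree at most three. Hence
$$
\mathbb E_{Q_0}\Big(\int L_{ue_i}\,(\gamma_1-\gamma_2)(\mathrm du)\Big)^2\le4\big(\tau_i^4n^{4/5}+12n^{-4}\big).
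$$
The total variation distance is at most half of the $L^2(Q_0)$ distance between the densities. Since $\tau_i\le n^{-1/2}$,
$$
\mathrm{TV}\Big(\int Q_{ue_i}\,\gamma_1(\mathrm du),\ \int Q_{ue_i}\,\gamma_2(\mathrm du)\Big)\le\tau_i^2n^{2/5}+4n^{-2}\le\tau_in^{-1/10}+4n^{-2}.
$$
Passing to the sum (2) and adding the other independent shifts cannot increase this distance. Replace the coordinates in $A$ one at a time, each first from $\gamma_2$ to $\gamma_1$ and then from $\gamma_1$ to $\gamma_0$. Averaging over $(\mathcal T,v)$ gives
$$
\mathrm{TV}\big((\mathcal T,v,R-y),\ (\mathcal T,v,R-y')\big)\le Sn^{-1/10}+\frac5n=o(1).
$$
Both output sets have at most $s$ elements. Thus, (8) implies
$$
\mathbb E|J'\cap\operatorname{supp}v|\ge\eta s/8-o(s).
$$

**Step 4: conclusion.** Since $\sigma_0^2(1+\beta^2)=\sigma^2$, we can write
$$
y'=\sqrt k(\sigma v+D_\sigma G')+r,\qquad r:=\sqrt k\Big(2\sigma\mathbf 1+\sigma_0\sum_{i\notin A}\xi_ie_i\Big).
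$$
Given $\mathcal T$, the vector $G'$ is standard Gaussian, and the blocks, $G'$, $v$, and $r$ are independent. Lemma 4.3, (6), and (7) give
$$
\frac{\eta s}{8}-o(s)\le\frac{160\,wS}{\ln^2n}+qS\sqrt n+o(s).
$$
Here $qS\sqrt n\le\kappa n^{-1/5}=o(1)$. Substituting $w=5e\kappa/\ln n$ yields $S\ge c\,s\ln^3n$ for large $n$. ∎

## D Proof of Proposition 5.4

We use the following guarantee of CountSketch (Charikar et al., 2004). For $z\in\mathbb R^n$ and an integer $B\ge1$, it maintains $O(B\log n)$ signed sums of coordinates of $z$. With probability at least $1-1/n$, it returns $\hat z$ with
$$
\|\hat z-z\|_\infty\le\|z_{-B}\|_2/\sqrt B,
$$
where $z_{-B}$ is $z$ with its $B$ entries of largest magnitude removed.

Put $\varepsilon:=1-\eta$, and normalize $\|x\|_p=1$ for the analysis. Let $z_i:=x_iE_i^{-1/p}$, where $E_1,\dots,E_n$ are independent standard exponential variables taken from the seed. The algorithm sketches $z$ and returns $\arg\max_i|\hat z_i|$.

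*Step 1: the largest entry.* The variables $|z_i|^{-p}$ are independent exponentials with rates $\mu_x(i)$. The index of the smallest one has law $\mu_x$. The smallest value is standard exponential, and its gap to the second smallest stochastically dominates a standard exponential.

With probability at least $1-\varepsilon/2$, the smallest value is at most $\ln(4/\varepsilon)$ and the gap is at least $\varepsilon/4$. On this event, the two largest magnitudes in $z$ differ by at least a constant $\Delta=\Delta(\varepsilon,p_0)\in(0,1]$.

*Step 2: the truncated second moment.* We have $\sum_i\mathbb P\{|z_i|>u\}\le\min\{n,u^{-p}\}$. The layer-cake formula gives
$$
\mathbb E\sum_i\min\{z_i^2,1\}\le\int_0^12u\min\{n,u^{-p}\}\,\mathrm du=n^{1-2/p}\Big(1+2\int_1^{n^{1/p}}t^{1-p}\,\mathrm dt\Big)\le2V_p(n).
$$
With probability at least $1-\varepsilon/4$, the sum is at most $B_0:=8V_p(n)/\varepsilon$. In that case, at most $B_0$ entries exceed $1$ in magnitude, and $\|z_{-B}\|_2^2\le B_0$ for every $B\ge B_0$. With $B:=\lceil16B_0/\Delta^2\rceil$, the sketching error is at most $\Delta/4$, so the algorithm finds the largest entry.

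*Step 3: precision.* With probability at least $1-1/n$, all multipliers $E_i^{-1/p}$ are at most $n$. The algorithm returns $\bot$ otherwise. Rounding the multipliers to multiples of $n^{-2}$ changes $z$ by at most $n^{-3/2}$ in $\ell_2$, which does not affect the conclusion of Step 2 for large $n$.

On an admissible stream, each counter then takes $O(\log n)$ bits. The total space is $O(V_p(n)\ln^2n)$, and the total variation error is at most $3\varepsilon/4+2/n\le\varepsilon$. ∎
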